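\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linktoc=page]{hyperref}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Pro}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{cor}[Theo]{Corollary}
\newtheorem{conj}[Theo]{Conjecture}
\newtheorem{prop}[Theo]{Properties}
\theoremstyle{definition}
\newtheorem{Defi}[Theo]{Definition}
\newtheorem{exam}[Theo]{Example}
\newtheorem{nota}[Theo]{Notation}
\newtheorem{hyp}[Theo]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[Theo]{Remark}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\sA{{\mathscr A}}
\def\cC{{\mathcal C}}
\def\cO{{\mathcal O}}
\def\dd{\mathrm{d}}
\renewcommand\phi{\varphi}
\renewcommand\epsilon{\varepsilon}
\newcommand{\nor}[1]{\lVert #1\rVert}
\newcommand{\hg}{{}_2F_1}
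\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}
\title[Solvable equations without Frobenius structure]{Solvable $p$-adic
differential equations without Frobenius structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper disproves Dwork's conjecture that an irreducible Fuchsian equation
with rational exponents, whose solutions converge in the generic disk, has a
strong Frobenius structure. For every prime $p$ we give an explicit
counterexample of order two over $\QQ$, with four singular points and
differential Galois group $\mathrm{SL}_2$. The obstruction is a transcendental
$p$-adic period of an elliptic curve. For odd $p$ we also give a counterexample
over $\QQ$ which is irreducible over the field of analytic elements, and a
counterexample over $\QQ_p$ whose singular points are distinct modulo~$p$.
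\end{abstract}
\maketitle

\section{Introduction}

The $p$-adic differential equations that come from geometry have a symmetry with
no complex counterpart: they are equivalent to their own pull-back by a power of
the Frobenius map. This equivalence is called a {\it strong Frobenius
structure}. It governs the growth of the solutions and the congruences between
their coefficients, and it is the tool by which zeta functions are computed from
differential equations. Its existence is difficult to read off from an equation
whose origin is not known. It is therefore natural to look for a criterion in
terms of simpler invariants, namely the radius of convergence and the exponents.

Let $p$ be a prime number, and let $E$ be the field of analytic elements, i.e.
the completion of $\CC_p(x)$ for the Gauss norm. We set $\partial:=\dd/\dd x$
and $\theta:=x\partial$. An operator $L$ with coefficients in $\CC_p(x)$ is {\it
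solvable} if its solutions at a generic point $t$ converge in the disk
$|x-t|<1$. A strong Frobenius structure is an equivalence over $E$ between $L$
and its pull-back by $x\mapsto x^q$, for some power $q>1$ of $p$ (cf.
Definition~\ref{def:frob}). The following conjecture goes back to the paper
\cite{Dwo74} in which Dwork introduced this notion. We state it in our own
words, and we discuss its possible variants below.

\begin{conj}[Dwork]\label{conj}
Let $L$ be an irreducible Fuchsian operator with rational function coefficients,
all of whose exponents are rational. If $L$ is solvable, then it has a strong
Frobenius structure.
\end{conj}

Solvability provides an infinite sequence of Frobenius antecedents, by the work
of Christol \cite{Chr81} and Christol--Dwork \cite{CD94}, and the conjecture
predicts that this sequence is periodic. The positive results concern rigid
equations. The Gauss equation is treated in \cite{Sal87}. Crew \cite{Cre17}
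proves the conjecture for rigid equations under some local conditions at $p$.
Frobenius structures on rigid connections are also constructed in
\cite{EG20,VM21,Ked19,XY26}. In the other direction, Christol and Mebkhout
\cite{CM97} attach $p$-adic exponents to an equation on an annulus, and these
must be rational if there is a Frobenius structure converging on the annulus
(see also \cite{Meb03}). This points to a possible obstruction in a residue disk
that contains several singular points. However, such exponents can rarely be
computed, and a Frobenius structure over $E$ is not assumed to converge on any
annulus. We are thus led to two questions:
\begin{itemize}
\item Does the conjecture hold in the first non-rigid case, that of order two
  with four singular points, at least for equations defined over $\QQ$?
\item Does it hold when the singular points are distinct modulo $p$?
\end{itemize}

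In this paper we show that both answers are negative. For $a\in 2p\ZZ_p$ and
$s\in\ZZ_p$, we consider the Heun operator
\begin{equation}\label{eq:heun}
  L_{a,s}:=\theta\,(1-x)(1-16ax)\,\theta+\bigl(s(s+1)-4a\bigr)x+12a\,x^2 .
\end{equation}
It is defined over $\QQ$ as soon as $a$ and $s(s+1)$ are rational. Our main
result reads as follows.

\begin{Theo}[Theorem~\ref{th:main}]\label{th:intro-main}
Let $p$ be any prime. Let $a\in2p\ZZ_p\setminus\{0\}$ and
$s\in\ZZ_p\setminus\{-\frac12\}$ be algebraic over $\QQ$.
\begin{itemize}
\item The operator $L_{a,s}$ is Fuchsian. Its exponents are $0,0$ at each of the
  points $0$, $1$, $\frac1{16a}$, and $\frac12,\frac32$ at infinity. Its
  differential Galois group over $\CC_p(x)$ is $\mathrm{SL}_2$.
\item Its solution $f\in1+x\QQ_p[[x]]$ satisfies $(2s+1)f\in\ZZ_p[[x]]$.
\item It is solvable.
\item It has no strong Frobenius structure.
\end{itemize}
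\end{Theo}

\begin{exam}
Take $p=3$, $a=3$ and $s=0$. Then
$L=\theta(1-x)(1-48x)\theta-12x+36x^2$. The coefficients of
$f=1+12x+321x^2+10674x^3+\cdots$ satisfy
\[(n+1)^2b_{n+1}=(49n^2+49n+12)\,b_n-12(4n^2-1)\,b_{n-1}.\]
All of them are $3$-adic integers and $L$ is solvable, yet $L$ is not equivalent
over $E$ to its pull-back by any of the maps $x\mapsto x^{3^h}$, $h\geq1$.
\end{exam}

Like the Legendre operator, $L_{a,s}$ becomes reducible over $E$. Moreover, its
singular points $\frac1{16a}$ and $\infty$ have the same reduction. The next two
results show that excluding these features does not save
Conjecture~\ref{conj}.

\begin{Theo}[Theorem~\ref{th:lame}]
Assume that $p$ is odd. Let $a\in p\ZZ_p$ and $\kappa\in\ZZ_p$ be nonzero
rational numbers, and set $Q:=x(1-x)(1-16ax)$. The Lam\'e operator
$Q\partial^2+\frac12Q'\partial+\kappa^2$ is Fuchsian with rational exponents,
solvable and irreducible over $E$, and it has no strong Frobenius structure. Its
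solution in $1+x\QQ[[x]]$ is $p$-integral, and the reduction of this solution is
transcendental over $\FF_p(x)$.
\end{Theo}

\begin{Theo}[Theorem~\ref{th:sep}]
Assume that $p$ is odd. There is a Fuchsian operator of order two over
$\QQ_p(x)$, with exponents in $\frac12\ZZ$ and six singular points distinct
modulo $p$, which is solvable and irreducible over $E$, and has no strong
Frobenius structure.
\end{Theo}

If one irregular singular point is allowed, an operator of the last kind exists
over $\QQ$ (cf. Proposition~\ref{pr:irr}). One restricted form of the conjecture
is not decided here: the one in which the operator is at the same time Fuchsian,
defined over a number field, and with singular points distinct modulo $p$.

The proof of the main result rests on two ingredients. For $\xi\in\ZZ_p$, let
$F_\xi:=\hg(-\xi,1+\xi;1;x)$ be the Legendre series. The first ingredient is a
$p$-adically convergent expansion
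\begin{equation}\label{eq:intro-exp}
  f=\sum_{j\in\ZZ}c_jF_{\xi+j},\qquad
  \xi+\frac12=\Bigl(s+\frac12\Bigr)\sum_{n\geq0}\binom{2n}{n}^2a^n .
\end{equation}
Expansions of Heun functions in hypergeometric functions are classical over
$\CC$ \cite{Erd44}. The family \eqref{eq:heun} is chosen so that the index $\xi$
has a closed form, which is transcendental by a theorem of Bertrand
\cite{Ber76}. The second ingredient detects the irrationality of $\xi$ over the
field $E$, with no overconvergence and no Liouville condition.

\begin{Theo}[Theorem~\ref{th:digits}]
Let $\xi\in\ZZ_p$. If $F_\xi(x)/F_\xi(x^q)$ is an analytic element for some
power $q>1$ of $p$, then $\xi\in\QQ$.
\end{Theo}

Here is the plan of the paper. Section~\ref{sec:prel} fixes the notation, and
contains the criteria that we use for solvability and irreducibility.

Section~\ref{sec:legendre} deals with the series $F_\xi$. We first show that it
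generates a module of rank one over $E$. We then prove that a Frobenius
structure on this module forces the digits of $\xi$ to be eventually periodic.

In Section~\ref{sec:floquet} we solve the Lam\'e equation by a series of Floquet
type, and we deduce the expansion \eqref{eq:intro-exp}.

Section~\ref{sec:main} contains the proofs of the three theorems on
Conjecture~\ref{conj}. The appendix collects what we need about residues and
about Bertrand's theorem.

\tableofcontents

\section{Preliminaries}\label{sec:prel}

\subsection{Definitions and notations}
We denote by $v$ the valuation of $\CC_p$ with $v(p)=1$, and by $\cO$ its ring
of integers. The letter $q$ always denotes a power $p^h$ with $h\geq1$.

\subsubsection{Analytic elements and Laurent series}
Let $\sA$ be the set of series $\sum_{n\in\ZZ}c_nx^n$ whose coefficients
$c_n\in\CC_p$ are bounded and tend to $0$ as $n\to-\infty$. It is a Banach
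algebra for the norm $\sup_n|c_n|$, and the kernel of $\theta$ on $\sA$ is
$\CC_p$. For $\alpha\in\CC_p$, the element $x-\alpha$ has an inverse in $\sA$,
of norm $1/\max(1,|\alpha|)$. This inverse involves only negative powers of $x$
if $|\alpha|<1$, and only nonnegative ones otherwise. We obtain a contracting
ring morphism $E\to\sA$, which is isometric since $E$ is a valued field. It
commutes with $\theta$ and with the substitution $\phi_q:x\mapsto x^q$.

\begin{hyp}
We identify $E$ with a closed subfield of $\sA$. Note that
$\ZZ_p[[x]]\subset\sA$.
\end{hyp}

\subsubsection{Differential modules}
A differential module over $E$ is a finite dimensional $E$-vector space $M$ with
an action of $\theta$ that satisfies the Leibniz rule. To a nonzero operator
$L\in E[\theta]$ we attach the module $M_L:=E[\theta]/E[\theta]L$. Let
$\mathbf m$ be a basis of $M$, written as a column. We define matrices $G_n$
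over $E$ by
\begin{equation}\label{eq:Gn}
  \binom{\theta}{n}\mathbf m=G_n\mathbf m,\qquad\text{where }
  \binom{\theta}{n}=\frac{x^n\partial^n}{n!}.
\end{equation}
The Taylor solution at a generic point $t$ is $\sum_nG_n(t)\,((x-t)/t)^n$.

\begin{Defi}
The module $M$ is {\it solvable} if $\limsup_n|G_n|^{1/n}\leq1$.
\end{Defi}

This condition does not depend on the basis. Duals and extensions of solvable
modules are solvable (cf. \cite[Lemma~6.2.8 and Chapter~9]{Ked}).

\begin{Defi}\label{def:frob}
Let $\phi_q^*M$ be the pull-back of $M$ by $\phi_q$, in which $\theta$ has the
matrix $qG_1(x^q)$. A {\it strong Frobenius structure} on $M$ is an isomorphism
$\phi_q^*M\simeq M$, for some $q$. We apply both definitions to an operator $L$
through $M_L$.
\end{Defi}

\begin{rem}
One often composes $\phi_q$ with a continuous automorphism of $\CC_p$. This does
not change the pull-back of our operators, since their coefficients lie in
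$\QQ_p(x)$.
\end{rem}

\begin{nota}
For $\lambda\in E$ we set $N(\lambda):=M_{\theta-\lambda}$. The dual of
$N(\lambda)$ is $N(-\lambda)$, and $\phi_q^*N(\lambda)=N(q\lambda(x^q))$. We
have $N(\lambda)\simeq N(\lambda')$ if and only if
$\lambda-\lambda'=\theta u/u$ for some $u\in E^\times$.
\end{nota}

\subsection{Bounded solutions}
The idea of the next lemma is due to Dwork \cite{Dwo73}.

\begin{Lem}\label{lem:bounded}
Let $L\in E[\theta]$ be nonzero, and let $g\in\sA$ be a nonzero solution of $L$.
Then $V:=E[\theta]g\subset\sA$ is a nonzero quotient of $M_L$, and in any basis
of $V$ the matrices $G_n$ are bounded. In particular $V$ is solvable. If $M_L$
is irreducible, then $L$ is solvable.
\end{Lem}

\begin{proof}
The operator $\binom\theta n$ multiplies $x^k$ by the integer $\binom kn$, so it
has norm at most $1$ on $\sA$. The space $V$ has finite dimension over the
complete field $E$. Hence the norm induced by $\sA$ is equivalent to the maximum
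norm in any basis, and the $G_n$ are bounded. If $M_L$ is irreducible, then
$M_L\simeq V$.
\end{proof}

\subsection{Operators attached to a double cover}\label{sec:cover}
Assume here that $p$ is odd. Let $R\in\ZZ_p[x]$ have positive even degree, unit
leading coefficient and squarefree reduction. We set $E':=E(y)$ with $y^2=R$,
and we denote by $\iota$ the involution $y\mapsto-y$. We extend $\phi_q$ to $E'$
by
\begin{equation}
  \phi_q(y):=y^q\bigl(R(x^q)/R(x)^q\bigr)^{1/2},
\end{equation}
where the square root is given by the binomial series. This is the only
extension with $|\phi_q(y)-y^q|<1$, so that $\phi_{p^h}=\phi_p^h$. We say that a
differential form is {\it logarithmic} if it equals $\dd u/u$ for some
$u\in E'^\times$.

To a form $\varpi=r\,\dd x$ with $r\in E^\times y$ we attach the operator
\begin{equation}\label{eq:Lvarpi}
  L_\varpi:=\partial^2-\frac{r'}{r}\,\partial-r^2
  =r^2\bigl((r^{-1}\partial)^2-1\bigr).
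\end{equation}
Its coefficients lie in $E$, and its solutions are $\exp(\pm\int\varpi)$.

\begin{Lem}\label{lem:cover}
\leavevmode
\begin{enumerate}
\item If $2\varpi$ is not logarithmic, then $L_\varpi$ is irreducible over $E$.
\item If $L_\varpi$ has a strong Frobenius structure, then
  $\phi_q^*\varpi-\varpi$ is logarithmic for some $q$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $M$ be the module of $L_\varpi$, and let $m$ be the class of $1$. The
vectors $m_\pm:=m\pm r^{-1}\partial m$ form a basis of $M\otimes_EE'$. They
satisfy $\partial m_\pm=\pm r\,m_\pm$, and $\iota$ exchanges them. Let $N_\pm$
be the submodules that they span.

If $2\varpi$ is not logarithmic, then $N_+\not\simeq N_-$. In this case $N_+$
and $N_-$ are the only submodules of rank one. Neither is stable under $\iota$,
which proves (1).

If $\phi_q^*M\simeq M$, then $\phi_q^*$ permutes the isomorphism classes of
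$N_+$ and $N_-$. Hence $\phi_{q^2}^*N_+\simeq N_+$, which gives (2) with $q^2$
in place of $q$.
\end{proof}

\section{The Legendre series and the Frobenius map}\label{sec:legendre}

In this section $p$ is any prime and $\xi\in\ZZ_p$. We write
\begin{equation}
  F_\xi=\sum_{n\geq0}A_n(\xi)x^n,\qquad
  A_n(\xi)=\frac{(-\xi)_n(1+\xi)_n}{n!^2}=\binom{\xi}{n}\binom{-1-\xi}{n}.
\end{equation}
Thus $F_\xi$ belongs to the multiplicative group $1+x\ZZ_p[[x]]$. It is killed
by $\theta^2-x(\theta-\xi)(\theta+1+\xi)$.

\subsection{The module of rank one generated by $F_\xi$}
The following fact comes from Dwork's work \cite{Dwo69,Dwo73}. We include the
short proof.

\begin{Pro}\label{pr:rankone}
The series $\lambda_\xi:=\theta F_\xi/F_\xi$ belongs to $E$, and
$N(\lambda_\xi)$ is solvable.
\end{Pro}

\begin{proof}
Suppose that $F_\xi$ and $\theta F_\xi$ are linearly independent over $E$. They
then form a basis of $E[\theta]F_\xi$, in which
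\[G_1=\begin{pmatrix}0&1\\[2pt]
-\dfrac{\xi(\xi+1)x}{1-x}&\dfrac{x}{1-x}\end{pmatrix},
\qquad (n+1)G_{n+1}=\theta G_n+G_n(G_1-n).\]
The entries of $G_n$ lie in $\QQ_p[x,\frac1{1-x}]$, so $|G_n|\geq|G_n(0)|$.
Since $G_1(0)^2=0$, the recurrence gives $G_n(0)=(-1)^{n-1}G_1(0)/n$ for
$n\geq1$. This is unbounded, in contradiction with Lemma~\ref{lem:bounded}.
Hence $\lambda_\xi\in E$. The module $EF_\xi\simeq N(\lambda_\xi)$ is solvable
by the same lemma.
\end{proof}

\begin{cor}\label{cor:contig}
Assume that $\xi\notin\ZZ$. Let $(c_j)_{j\in\ZZ}$ be a family in $\QQ_p$ which
tends to $0$ as $|j|\to\infty$. Then $\sum_jc_jF_{\xi+j}\in EF_\xi$.
\end{cor}

\begin{proof}
The Legendre functions satisfy the classical relation
\[(\xi+1)F_{\xi+1}=(\xi+1)(1-2x)F_\xi+2(1-x)\,\theta F_\xi .\]
By Proposition~\ref{pr:rankone} we get $F_{\xi+1}/F_\xi\in E^\times$. Applying
this to all the $\xi+j$, we find $F_{\xi+j}/F_\xi\in E$ for every $j\in\ZZ$.
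These quotients lie in $1+x\ZZ_p[[x]]$, so they have norm $1$. Therefore
$\sum_jc_jF_{\xi+j}/F_\xi$ converges in $E$.
\end{proof}

\subsection{A periodicity lemma}
The argument below is of the kind used in the theory of automatic sequences (cf.
\cite{DL87}).

\begin{Lem}\label{lem:periodic}
Let $F=\sum_nA_nx^n\in1+x\ZZ_p[[x]]$, and assume that $F(x)/F(x^q)\in E$. Then
for all integers $k,m\geq1$, the sequence $(A_{p^im}\bmod p^k)_{i\geq0}$ is
eventually periodic.
\end{Lem}

\begin{proof}
Choose $r\in\overline\QQ_p(x)$ with $\nor{F(x)/F(x^q)-r}\leq|p|^k$. We subtract
from $r$ its polar parts at the poles in the open unit disk. This removes
exactly the negative powers from its expansion, so the inequality is preserved.
We can then write $r=P/B$, where $B(0)=1$ and $P,B$ are polynomials over the
ring of integers $\cO_K$ of a finite extension $K$ of $\QQ_p$. Over the finite
ring $\cO_K/p^k$ we have
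\begin{equation}\label{eq:mahler}
  F(x)=\frac{P(x)}{B(x)}F(x^q).
\end{equation}
Iterating \eqref{eq:mahler} replaces $q$ by a power and does not change $K$. So
we may assume that $q=p^h$ is a power of the cardinality of the residue field of
$K$.

From now on we compute over $\cO_K/p^k$. Let $\pi$ be a uniformizer, and let
$\ell$ be such that $\pi^\ell=0$ in this ring. We set $n:=2\ell+1$. Since
$B(x^q)\equiv B(x)^q\bmod\pi$, the binomial formula shows that $B(x^q)^n$ is
divisible by $B^{q(n-\ell)}$, hence by $B^{n+1}$. We write
$B(x^q)^n=B^{n+1}C$, with $C$ a polynomial.

Let $\psi$ be the operator $\sum_jc_jx^j\mapsto\sum_jc_{qj}x^j$. For any
polynomial $T$, \eqref{eq:mahler} gives
\[\psi\bigl(TB^{-n}F\bigr)=\psi\bigl(TPC\cdot B(x^q)^{-n}F(x^q)\bigr)
=\psi(TPC)\,B^{-n}F.\]
Hence $\psi^iF=T_iB^{-n}F$, where $T_0:=B^n$ and $T_{i+1}:=\psi(T_iPC)$. As
$\deg T_{i+1}\leq(\deg T_i+\deg PC)/q$, the $T_i$ lie in a finite set. Each of
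them determines the next one, so $(\psi^iF)_i$ is eventually periodic. We
conclude by looking at the coefficients of $x^{p^jm}$ for $0\leq j<h$.
\end{proof}

\subsection{The digits of the index}

\begin{nota}
Write $\xi=\sum_{j\geq0}d_jp^j$ with $0\leq d_j<p$, and set
$\xi_i:=\sum_{j\geq0}d_{i+j}p^j$. The digits of $-1-\xi$ are the $p-1-d_j$.
\end{nota}

\begin{Lem}\label{lem:kummer}
For all $i,m\geq0$ we have $v(A_{p^im}(\xi))=v(A_m(\xi_i))$.
\end{Lem}

\begin{proof}
Counting the multiples of $p^j$ in the numerator and in the denominator of
$\binom\xi n$, we obtain Kummer's formula
\[v\left(\binom\xi n\right)=\#\{j\geq1;\ (n\bmod p^j)>(\xi\bmod p^j)\},\]
where residues are taken in $[0,p^j)$. Take $n=p^im$. The condition fails for
$j\leq i$. For $j=i+j'$ it is equivalent to
$(m\bmod p^{j'})>(\xi_i\bmod p^{j'})$. So $\binom\xi{p^im}$ and
$\binom{\xi_i}m$ have the same valuation. The same applies to $-1-\xi$, whose
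$i$-th shift is $-1-\xi_i$.
\end{proof}

Since $F_\xi=F_{-1-\xi}$, these valuations see a block of digits only up to the
involution $d\mapsto p-1-d$. The last step of the next proof deals with this
ambiguity.

\begin{Theo}\label{th:digits}
Let $\xi\in\ZZ_p$. If $F_\xi(x)/F_\xi(x^q)\in E$ for some $q$, then
$\xi\in\QQ$.
\end{Theo}

\begin{proof}
Suppose that $\xi\notin\QQ$, i.e. that $(d_j)$ is not eventually periodic. We
set $z_i:=\xi_i(\xi_i+1)$ and
\begin{equation}\label{eq:W}
  W_i(m):=v(A_m(\xi_i))=\sum_{t=0}^{m-1}v\bigl((\xi_i-t)(\xi_i+1+t)\bigr)-2v(m!).
\end{equation}
By Lemmas~\ref{lem:periodic} and~\ref{lem:kummer}, the sequence
$i\mapsto\min(k,W_i(m))$ is eventually periodic for all $k$ and $m$.

{\bf Step 1: for each $m$, the sequence $(W_i(m))_i$ is bounded.} We have
$W_i(1)=v(\xi_i)+v(\xi_i+1)$. This is the length of the run of digits $0$, or of
digits $p-1$, that starts at position $i$. It is finite since $\xi\notin\ZZ$.
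Along a run it decreases by one at each step, until it reaches $1$. So the set
$\{i;\ W_i(1)\leq1\}$ is infinite. This set is eventually periodic, hence its
gaps are bounded, and the lengths of the runs are bounded too.

The digits of an integer $t\in\ZZ$ are eventually all $0$ or all $p-1$.
Therefore $v(\xi_i-t)$ is bounded in $i$, and the claim follows from
\eqref{eq:W}.

{\bf Step 2: for each $k$, the sequence $(z_i\bmod p^k)_i$ is eventually
periodic.} By Step~1, the sequence $(W_i(m))_i$ is itself eventually periodic.
We have $(\xi_i-t)(\xi_i+1+t)=z_i-t(t+1)$. Taking the difference
$W_i(t+1)-W_i(t)$, we see that $i\mapsto v(z_i-t(t+1))$ is eventually periodic
for every $t\geq0$. Hence so is the sequence of sets
\[\{t;\ 0\leq t<p^k,\ z_i\equiv t(t+1)\bmod p^k\}.\]
Such a set contains $\xi_i\bmod p^k$. It is thus nonempty, and it determines
$z_i\bmod p^k$.

{\bf Step 3: conclusion.} Call an index $i$ {\it good} if $d_i\neq p-1-d_i$.
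This means that $2\xi_i+1$ is a unit, or again that $4z_i+1$ is a unit. The set
of good indices is infinite, since $(d_j)$ is not eventually constant, and it is
eventually periodic by Step~2. Let $\ell$ bound the distance between consecutive
good indices. Choose $i_0$ and $n\geq1$ such that
$z_{i+n}\equiv z_i\bmod p^{\ell+1}$ for all $i\geq i_0$.

Let $i\geq i_0$ be good. In the product
\[z_{i+n}-z_i=(\xi_{i+n}-\xi_i)(\xi_{i+n}+1+\xi_i)\]
the two factors differ by a unit. So one of them is divisible by $p^{\ell+1}$,
and one of the following holds:
\begin{itemize}
\item $d_{j+n}=d_j$ for all $j$ with $i\leq j\leq i+\ell$;
\item $d_{j+n}=p-1-d_j$ for all $j$ with $i\leq j\leq i+\ell$.
\end{itemize}
The next good index $i'$ lies in this range, and $d_{i'}\neq p-1-d_{i'}$. Hence
the same alternative holds at $i$ and at $i'$. By induction, one of the two
formulas holds for all large $j$. In both cases $d_{j+2n}=d_j$ for all large
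$j$, which is a contradiction.
\end{proof}

\begin{cor}\label{cor:nofrob}
If $N(\lambda_\xi)$ has a strong Frobenius structure, then $\xi\in\QQ$.
\end{cor}

\begin{proof}
There are $q$ and $u\in E^\times$ with
$\theta u/u=\lambda_\xi-q\lambda_\xi(x^q)$. Then $\theta$ kills the element
$u^{-1}F_\xi(x)/F_\xi(x^q)$ of $\sA$, which is therefore a constant. So
$F_\xi(x)/F_\xi(x^q)\in E$, and Theorem~\ref{th:digits} applies.
\end{proof}

\section{Floquet expansions}\label{sec:floquet}

\begin{hyp}
In this section $p$ is any prime, $a\in2p\ZZ_p$ and $\kappa\in\frac12\ZZ_p$. We
set
\begin{equation}\label{eq:Omega}
  \Omega:=\sum_{n\geq0}\binom{2n}n^2a^n\in1+4a\ZZ_p,\qquad \nu:=\kappa\Omega,
\end{equation}
\begin{equation}\label{eq:lame}
  Q:=x(1-x)(1-16ax),\qquad
  \Lambda_{a,\kappa}:=Q\partial^2+\tfrac12Q'\partial+\kappa^2 .
\end{equation}
\end{hyp}

\subsection{The Lam\'e equation}
Let $\ZZ_p\langle w^{\pm1}\rangle$ be the ring of series $\sum_{j\in\ZZ}c_jw^j$
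with $c_j\in\ZZ_p$ and $c_j\to0$ as $|j|\to\infty$. It contains
\begin{equation}
  \rho:=\sum_{n\geq0}\binom{2n}na^n(2-w-w^{-1})^n .
\end{equation}
If we set $x=(2-w-w^{-1})/4$, then $\rho^2=1/(1-16ax)$.

\begin{Lem}\label{lem:e}
There is a series $e=\sum_je_jw^j\in1+a\ZZ_p\langle w^{\pm1}\rangle$ such that
$e(1)=1$ and
\begin{equation}\label{eq:e}
  \kappa\rho\,\frac{\dd w}w=\nu\,\frac{\dd w}w+\frac{\dd e}e .
\end{equation}
\end{Lem}

\begin{proof}
Write $\rho=\sum_j\rho_jw^j$, so that $\rho_j=\rho_{-j}$. The constant term of
$(2-w-w^{-1})^n$ is $\binom{2n}n$, hence $\rho_0=\Omega$. For $j\neq0$, only the
terms with $n\geq|j|$ contribute to $\rho_j$, and for these $\binom{2n}n$ is
even. Thus $\rho_j\in2a^{|j|}\ZZ_p$. It follows that $\kappa\rho_j/j$ lies in
$a\ZZ_p$ and tends to $0$. Since $a\in2p\ZZ_p$, the series
\[e:=\exp\Bigl(\sum_{j\neq0}\frac{\kappa\rho_j}{j}\,w^j\Bigr)\]
converges in $1+a\ZZ_p\langle w^{\pm1}\rangle$, and it has the required
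properties.
\end{proof}

The substitution $w=\exp(t)$ defines a ring morphism
$\ZZ_p\langle w^{\pm1}\rangle\to\QQ_p[[t]]$, where sums converge coefficient by
coefficient. We set $\sigma:=\sinh(t/2)$. Then $\QQ_p[[t]]=\QQ_p[[\sigma]]$ and
$x=-\sigma^2$.

\begin{Pro}\label{pr:lame}
The operator $\Lambda_{a,\kappa}$ kills the two series
\begin{align}
  g_0&:=\sum_{j\in\ZZ}e_j\;\hg\bigl(\nu+j,-\nu-j;\tfrac12;x\bigr),
  \label{eq:g0}\\
  g_1&:=\sigma\sum_{j\in\ZZ}2(\nu+j)\,e_j\;
  \hg\bigl(\tfrac12+\nu+j,\tfrac12-\nu-j;\tfrac32;x\bigr).\label{eq:g1}
\end{align}
Moreover $g_0=1+O(x)$ and $g_1=\sigma(2\kappa+O(x))$.
\end{Pro}

\begin{proof}
Let $g:=\exp(\nu t)\,e=\sum_je_j\exp((\nu+j)t)$ and
$D:=\rho^{-1}\,\dd/\dd t$. By \eqref{eq:e} we have $Dg=\kappa g$. In particular
$g=1+\kappa t+O(t^2)$. From $(\dd x/\dd t)^2=x^2-x$ we get $(Dx)^2=-Q$. Hence
$D^2=-Q\partial^2-\frac12Q'\partial$ on the field $\QQ_p(\!(t)\!)$, and
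$\Lambda_{a,\kappa}\,g=0$. Since $\Lambda_{a,\kappa}$ commutes with
$t\mapsto-t$, it kills the even part and the odd part of $g$. These are $g_0$
and $g_1$, by the classical identities
\begin{equation}\label{eq:cheb}
\begin{aligned}
  \cosh(\mu t)&=\hg\bigl(\mu,-\mu;\tfrac12;x\bigr),\\
  \sinh(\mu t)&=2\mu\sigma\;\hg\bigl(\tfrac12+\mu,\tfrac12-\mu;\tfrac32;x\bigr).
\end{aligned}
\end{equation}
The last assertion follows from $\sigma=t/2+O(t^3)$.
\end{proof}

\subsection{The Heun equation}
We now pass to $L_{a,s}$ by an Euler transformation, performed on the
coefficients. By \eqref{eq:heun}, a series $\sum_{n\geq0}b_nx^n$ is a solution
of $L_{a,s}$ if and only if, with $b_{-1}=0$, we have for all $n\geq0$
\begin{equation}\label{eq:rec}
\begin{split}
  (n+1)^2b_{n+1}={}&\bigl((1+16a)n(n+1)+4a-s(s+1)\bigr)b_n\\
  &-4a(4n^2-1)b_{n-1}.
\end{split}
\end{equation}
In particular there is a unique solution $f\in1+x\QQ_p[[x]]$.

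\begin{Pro}\label{pr:heun}
Let $s\in\ZZ_p$. We take $\kappa=s+\frac12$, and we set $\xi:=\nu-\frac12$. Then
$\xi\in\ZZ_p$ and
\begin{equation}\label{eq:floquet}
  (2s+1)f=\sum_{j\in\ZZ}(2\xi+2j+1)\,e_j\,F_{\xi+j}.
\end{equation}
\end{Pro}

\begin{proof}
We have $\xi=s+(2s+1)(\Omega-1)/2\in\ZZ_p$. Write $g_1=\sum_nS_n\sigma x^n$. For
any $r$ we have
\[\Lambda_{a,\kappa}\,x^r=r\bigl(r-\tfrac12\bigr)x^{r-1}
-\bigl((1+16a)r^2-\kappa^2\bigr)x^r+16a\,r\bigl(r+\tfrac12\bigr)x^{r+1},\]
and $\sigma x^n$ is differentiated in the same way as $x^{n+1/2}$. So
Proposition~\ref{pr:lame} gives
\[(n+1)\bigl(n+\tfrac32\bigr)S_{n+1}
=\Bigl((1+16a)\bigl(n+\tfrac12\bigr)^2-\kappa^2\Bigr)S_n
-16a\,n\bigl(n-\tfrac12\bigr)S_{n-1}.\]
We set $b_n:=S_n\,(\frac32)_n/n!$. Multiplying the last equality by
$(\frac32)_n/n!$, we get
\[(n+1)^2b_{n+1}=\Bigl((1+16a)\bigl(n+\tfrac12\bigr)^2-\kappa^2\Bigr)b_n
-16a\bigl(n^2-\tfrac14\bigr)b_{n-1}.\]
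This is \eqref{eq:rec}. As $b_0=2\kappa$, we obtain $\sum_nb_nx^n=(2s+1)f$. On
the other hand, \eqref{eq:g1} gives
\[b_n=\sum_j2(\nu+j)\,e_j\,\frac{(1+\xi+j)_n(-\xi-j)_n}{n!^2}
=\sum_j(2\xi+2j+1)\,e_j\,A_n(\xi+j),\]
which proves \eqref{eq:floquet}.
\end{proof}

\section{Equations without Frobenius structure}\label{sec:main}

This section has three parts. The first proves the main result. The second
treats the Lam\'e equation, which stays irreducible over $E$. In the third we
replace the degenerating elliptic curve by an ordinary one, in order to separate
the singular points.

\subsection{The main result}

\begin{Theo}\label{th:main}
Let $p$ be any prime. Let $a\in2p\ZZ_p\setminus\{0\}$ and
$s\in\ZZ_p\setminus\{-\frac12\}$ be algebraic over $\QQ$.
\begin{enumerate}
\item The operator $L_{a,s}$ is Fuchsian. Its exponents are $0,0$ at each of the
  points $0$, $1$, $\frac1{16a}$, and $\frac12,\frac32$ at infinity. Its
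  differential Galois group over $\CC_p(x)$ is $\mathrm{SL}_2$.
\item Its solution $f\in1+x\QQ_p[[x]]$ satisfies $(2s+1)f\in\ZZ_p[[x]]$.
\item It is solvable.
\item It has no strong Frobenius structure.
\end{enumerate}
In particular Conjecture~\ref{conj} is false over $\QQ$ for every $p$.
\end{Theo}

\begin{proof}
(1) We have $x^{-1}L_{a,s}=\partial Q\partial+s(s+1)-4a+12ax$. So the three
simple zeros of $Q$ are regular singular points with exponents $0,0$. The part
of degree two in $x$ of $L_{a,s}$ is $4ax^2(2\theta+1)(2\theta+3)$. So infinity
is a regular singular point with exponents $\frac12,\frac32$.

Suppose that $L_{a,s}$ has a right factor of order one over $\CC_p(x)$. This
factor is Fuchsian, and its exponent at every finite point is an integer. The
sum of all its exponents is zero, so its exponent at infinity is an integer too,
which is impossible. Hence the Galois group is irreducible. It lies in
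$\mathrm{SL}_2$, because the Wronskian $1/Q$ is rational. It contains a
nontrivial unipotent element, because the two exponents at $0$ are equal. It is
therefore $\mathrm{SL}_2$.

(2) This follows from \eqref{eq:floquet}.

(3) By Proposition~\ref{pr:transc} the number $\Omega$ is transcendental, hence
\begin{equation}\label{eq:irr}
  \xi=\bigl(s+\tfrac12\bigr)\Omega-\tfrac12\notin\QQ .
\end{equation}
By \eqref{eq:floquet} and Corollary~\ref{cor:contig}, we have
$f\in E^\times F_\xi$. So the module $M$ of $L_{a,s}$ has the quotient
$Ef=EF_\xi\simeq N(\lambda_\xi)$. Since the Wronskian is rational, the module
$\bigwedge^2M$ is trivial. We obtain an exact sequence
\begin{equation}\label{eq:exact}
  0\to N(-\lambda_\xi)\to M\to N(\lambda_\xi)\to0 .
\end{equation}
By Proposition~\ref{pr:rankone}, the module $N(\lambda_\xi)$ and its dual are
solvable. Hence so is $M$.

(4) Suppose that $\phi_q^*M\simeq M$. By \eqref{eq:exact} and the
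Jordan--H\"older theorem, $\phi_q^*$ permutes the isomorphism classes of
$N(\lambda_\xi)$ and $N(-\lambda_\xi)$. Hence
$\phi_{q^2}^*N(\lambda_\xi)\simeq N(\lambda_\xi)$. Corollary~\ref{cor:nofrob}
then gives $\xi\in\QQ$, which contradicts \eqref{eq:irr}.
\end{proof}

\begin{rem}
The transcendence of $\Omega$ is used only for \eqref{eq:irr}, and the failure
of the conjecture does not depend on it. Indeed, let $a\in2p\ZZ$ be nonzero, let
$n\equiv1\bmod8p$ be an integer which is not a square, and set
$s':=(\sqrt n-1)/2\in\ZZ_p$. The operators $L_{a,0}$ and $L_{a,s'}$ are defined
over $\QQ$. The corresponding values of $2\xi+1$ are $\Omega$ and
$\sqrt n\,\Omega$, and at least one of them is irrational.
\end{rem}

\subsection{An equation irreducible over the analytic elements}

\begin{Theo}\label{th:lame}
Assume that $p$ is odd. Let $a\in p\ZZ_p$ and $\kappa\in\ZZ_p$ be nonzero
rational numbers. The operator $\Lambda_{a,\kappa}$ is Fuchsian, with exponents
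$0,\frac12$ at each of its four singular points. It is solvable and irreducible
over $E$, and it has no strong Frobenius structure. Its solution
$g_0\in1+x\QQ[[x]]$ is $p$-integral, and $g_0\bmod p$ is transcendental over
$\FF_p(x)$.
\end{Theo}

\begin{proof}
The exponents are read off from \eqref{eq:lame}. We apply
Section~\ref{sec:cover} with $R=x^2-x$. The function $w:=1-2x+2y$ is a
coordinate on the conic $y^2=R$ and on its reduction. It satisfies
$x=(2-w-w^{-1})/4$ and $\dd w/w=-\dd x/y$. Thus $\rho\in E$, and the series $e$
of Lemma~\ref{lem:e} is an element of $E'$ with $|e-1|<1$. We set
\[\varpi:=\kappa\rho\,\frac{\dd w}w=r\,\dd x,\qquad r=-\kappa\rho/y .\]
Then $r^2=-\kappa^2/Q$, so that $\Lambda_{a,\kappa}=QL_\varpi$.

Let $P$ be the point $w=0$ of the reduction. The functions $\phi_q(w)$ and
$\phi_q(e)$ reduce to $w^q$ and $1$. By \eqref{eq:e} and
Properties~\ref{prop:res}, we have
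\[\Res_P\varpi=\nu,\qquad\Res_P\phi_q^*\varpi=q\nu,\]
whereas the residue of a logarithmic form is an integer. Since
$\nu=\kappa\Omega$ is irrational by Proposition~\ref{pr:transc}, neither
$2\varpi$ nor $\phi_q^*\varpi-\varpi$ is logarithmic. By Lemma~\ref{lem:cover},
the operator is irreducible over $E$ and has no strong Frobenius structure.

For $\mu\in\ZZ$, the series $\hg(\mu,-\mu;\frac12;x)$ is a Chebyshev polynomial
in $1-2x$, so it has integer coefficients. These coefficients are polynomials in
$\mu$, hence they lie in $\ZZ_p$ for all $\mu\in\ZZ_p$. By \eqref{eq:g0} we get
$g_0\in\ZZ_p[[x]]$, and the operator is solvable by Lemma~\ref{lem:bounded}.

Finally, since $e\equiv1\bmod p$, we have
$g_0\equiv\hg(\nu,-\nu;\frac12;x)\bmod p$. We substitute $w=1+T$, i.e.
$x=-T^2/(4+4T)$. By \eqref{eq:cheb},
\[2g_0\equiv(1+T)^\nu+(1+T)^{-\nu}\pmod p .\]
If $g_0\bmod p$ were algebraic over $\FF_p(x)$, then $(1+T)^\nu\in\FF_p[[T]]$
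would be algebraic over $\FF_p(T)$. By a theorem of Mend\`es France and van der
Poorten \cite{MvdP86}, this happens only for $\nu\in\QQ$.
\end{proof}

\subsection{Singular points distinct modulo $p$}
Assume that $p$ is odd. We now apply Section~\ref{sec:cover} with
\[R=1+bx^2+cx^4,\qquad b,c\in\ZZ_p,\quad c(b^2-4c)\in\ZZ_p^\times,\]
and we assume that the curve $\cC:y^2=R$, of genus one, has ordinary reduction.
Such $b$ and $c$ exist. Indeed, take $c$ to be a non-square modulo $p$. The
Hasse invariant is the coefficient of $x^{p-1}$ in $R^{(p-1)/2}$. It is a monic
polynomial of degree $(p-1)/2$ in $b$, so it does not vanish on all of $\FF_p$.

We recall some standard facts (cf. \cite{Kat73,vdP86}). The space
$H^1_{\rm dR}(\cC/\QQ_p)$ has the basis $\dd x/y$, $x^2\dd x/y$. It embeds in
the Monsky--Washnitzer cohomology of the affine curve $\{y\neq0\}$, on which
Frobenius is induced by $\phi_p$. Exactly one of the two eigenvalues of
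Frobenius on $H^1_{\rm dR}$ is a $p$-adic unit. This eigenvalue $\alpha$ is an
algebraic number of complex absolute value $\sqrt p$, and its eigenline is not
the line of $\dd x/y$. Hence there are $\beta\in\QQ_p$ and $u_1\in E'$ such that
\begin{equation}\label{eq:unitroot}
  \phi_p^*\eta=\alpha\eta+\dd u_1,\qquad\text{where }
  \eta:=(x^2+\beta)\frac{\dd x}y .
\end{equation}

We embed $E'$ in $\sA$ by sending $y$ to the series
$Y(x):=R^{1/2}\in1+x\ZZ_p[[x]]$. Let $Z=\sum_{n\geq1}Z_nx^n$ be the primitive of
$\eta$. It is classical that $Z$ is bounded. Indeed, by \eqref{eq:unitroot} the
series $Z(x^p)-\alpha Z(x)$ differs from $u_1$ by a constant. As $\alpha$ is a
unit, induction on $v(n)$ gives $|Z_n|\leq|u_1|$.

\begin{Lem}\label{lem:notlog}
For $\gamma\in\CC_p^\times$ and $g\in E'$, the form $\gamma\eta+\dd g$ is not
logarithmic.
\end{Lem}

\begin{proof}
We use Properties~\ref{prop:res}. At a finite point of the reduction of $\cC$,
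the expansion of $\eta$ has no negative powers. At each of the two points at
infinity, with the parameter $t=1/x$, it is $t^{-2}\dd t$ times a power series
in $t^2$. So all the residues of $\eta$ vanish.

Suppose that $\gamma\eta+\dd g=\dd u/u$, with $|u|=1$. Then the reduction of $u$
has no zeros and no poles, so it is constant. After scaling we have $|u-1|<1$,
and $\log u\in E'$. Hence $\eta=\dd\zeta$ for some $\zeta\in E'$. Since
$\iota^*\eta=-\eta$, we may replace $\zeta$ by $(\zeta-\iota\zeta)/2$ and assume
that $\iota\zeta=-\zeta$.

Let $\bar\zeta\neq0$ be the reduction of a scalar multiple of $\zeta$ of norm
$1$. By the shape of the expansions of $\eta$, the function $\bar\zeta$ has no
finite poles, and at most simple poles at the two points at infinity. By the
Riemann--Roch theorem it is a linear combination of $1$ and $x$. This
contradicts $\iota\bar\zeta=-\bar\zeta$.
\end{proof}

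\begin{Pro}\label{pr:ordinary}
Let $\varpi=r\,\dd x$ with $r\in E^\times y$. Assume that
$\varpi=\gamma\eta+\dd u/u$, where $u\in E'^\times$, $\gamma\in\QQ_p^\times$ and
$\nor{\gamma Z}\leq|p|$. Then $L_\varpi$ is irreducible over $E$ and solvable,
and it has no strong Frobenius structure.
\end{Pro}

\begin{proof}
By Lemma~\ref{lem:notlog} the form $2\varpi$ is not logarithmic. So $L_\varpi$
is irreducible over $E$, by Lemma~\ref{lem:cover}. It has the nonzero solution
$u\exp(\gamma Z)\in\sA$, so it is solvable by Lemma~\ref{lem:bounded}.

Let $q=p^h$. By \eqref{eq:unitroot}, the form $\phi_q^*\varpi-\varpi$ is the sum
of $\gamma(\alpha^h-1)\eta$, of an exact form and of a logarithmic form. Since
$\alpha^h\neq1$, it is not logarithmic. We conclude by Lemma~\ref{lem:cover}.
\end{proof}

It remains to trade the double poles of $\eta$ for simple poles.

\begin{Theo}\label{th:sep}
Assume that $p$ is odd. Let $\tau\in p\ZZ_p\setminus\{0\}$ be small enough, and
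set
\begin{equation}
  \varpi:=2\Bigl(\frac{Y(\tau)}{x-\tau}+cZ(\tau)\Bigr)\frac{\dd x}y .
\end{equation}
Then $L_\varpi$ is a Fuchsian operator over $\QQ_p(x)$. It has exponents in
$\frac12\ZZ$, and six singular points which are distinct modulo $p$. It is
solvable and irreducible over $E$, and it has no strong Frobenius structure.
\end{Theo}

\begin{proof}
The coefficients lie in $\QQ_p(x)$ by \eqref{eq:Lvarpi}. Let $z$ be a local
coordinate at a point of $\mathbb P^1$, and suppose that $\varpi$ is $z^k\dd z$
times a unit. By \eqref{eq:Lvarpi}, the point is ordinary if $k=0$, and regular
singular with exponents $0,k+1$ if $k\in\{-\frac12,1\}$. If $k=-1$, it is
regular singular with exponents $\pm\Res\varpi$. Therefore the singular points
are:
\begin{itemize}
\item the four roots of $R$, with exponents $0,\frac12$;
\item the point $\tau$, with exponents $\pm2$;
\item the point $\tau-Y(\tau)/(cZ(\tau))$, read as $\infty$ if $Z(\tau)=0$, with
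  exponents $0,2$.
\end{itemize}
For $|Z(\tau)|<1$, the last two points reduce to $0$ and $\infty$. The roots of
$R$ are units, and they are distinct modulo $p$.

A direct computation gives the classical identity for the interchange of
argument and parameter:
\[Y(t)\frac{\partial}{\partial t}\Bigl(\frac{Y(t)}{x-t}\Bigr)
-y\,\frac{\partial}{\partial x}\Bigl(\frac{y}{t-x}\Bigr)=c\,(x^2-t^2).\]
We regard it as an identity in $E'[[t]]$, divide it by $Y(t)$, and integrate
term by term from $t=0$ to $t=\tau$. We set
\[J:=\int_0^\tau\frac{\dd t}{Y(t)}\in\QQ_p,\qquad
H:=\int_0^\tau\frac{\dd t}{(t-x)Y(t)}\in E .\]
The coefficients of both integrands have norm at most $1$, and
$|\tau^n/n|<|\tau|$ for $n\geq2$. So the series converge, with $|J|=|\tau|$ and
$|H|\leq|\tau|$. Writing $x^2-t^2=(x^2+\beta)-(t^2+\beta)$, we obtain
\[\frac{Y(\tau)}{x-\tau}+cZ(\tau)=\frac1x+y\,\partial(yH)+cJ\,(x^2+\beta).\]
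The form $2\,\dd x/(xy)$ is the logarithmic differential of $x^2/(2+bx^2+2y)$.
Hence
\[\varpi=2cJ\,\eta+\frac{\dd u}u,\qquad
u:=\frac{x^2\exp(2yH)}{2+bx^2+2y}\in E'^\times .\]
For small $\tau$ we have $\nor{2cJZ}\leq|p|$, and Proposition~\ref{pr:ordinary}
applies.
\end{proof}

The number $Z(\tau)$ has no reason to be algebraic. If we keep the double poles,
complex multiplication gives an example over $\QQ$.

\begin{Pro}\label{pr:irr}
Assume that $p\equiv1\bmod4$. The operator
\[x(1-x^4)\,\partial^2-2\,\partial-p^2x^5\]
is solvable and irreducible over $E$, and it has no strong Frobenius structure.
Its six singular points are distinct modulo $p$. The five finite ones are
regular, with rational exponents.
\end{Pro}

\begin{proof}
Take $R=1-x^4$, which is ordinary for these $p$. The automorphism
$(x,y)\mapsto(\sqrt{-1}\,x,y)$ is defined over $\ZZ_p$ and commutes with
Frobenius. It has distinct eigenvalues on $\dd x/y$ and $x^2\dd x/y$, so
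$\beta=0$ and
\[Z=\sum_{n\geq0}\binom{2n}n\frac{x^{4n+3}}{4^n(4n+3)} .\]
If $p^i$ divides $4n+3$, with $i\geq1$, then
$(n\bmod p^i)=3(p^i-1)/4>p^i/2$. Hence $v\bigl(\binom{2n}n\bigr)\geq v(4n+3)$,
and $\nor Z\leq1$. The given operator is $x(1-x^4)L_{p\eta}$, so
Proposition~\ref{pr:ordinary} applies. The exponents are $0,3$ at $0$, and
$0,\frac12$ at the roots of $R$.
\end{proof}

\section{Appendix}

\subsection{Residues of analytic elements}

\begin{Lem}\label{lem:res}
Let $u=\sum_jc_jx^j\in\sA$ have norm $1$, and assume that $|c_j|=1$ for some
$j$. Let $n$ be the smallest such index. Then $u$ has an inverse of norm $1$,
and the constant term of $\theta u/u$ is $n$.
\end{Lem}

\begin{proof}
The series $u_0:=\sum_{j\geq n}c_jx^{j-n}$ is a unit of $\cO[[x]]$. We have
$u=x^nu_0(1+\epsilon)$ with $\nor\epsilon<1$. So $u$ has an inverse of norm $1$,
and
\[\theta u/u=n+\theta u_0/u_0+\theta\log(1+\epsilon).\]
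The last two terms have no constant term.
\end{proof}

We keep the notation of Section~\ref{sec:cover}. The curve $y^2=R$ has a smooth
proper model $\cC$ over $\cO$, and $E'$ is the completion of its function field
for the norm attached to the special fiber. Let $P$ be a closed point of the
special fiber, and let $t\in\cO_{\cC,P}$ lift a uniformizer at $P$. Taylor
expansion embeds $\cO_{\cC,P}$ in $\cO[[t]]$. Up to a scalar, a nonzero rational
function is a quotient of two elements of $\cO_{\cC,P}$ with nonzero reduction.
By Lemma~\ref{lem:res}, the expansion therefore extends to an isometric
embedding of $E'$ in the ring $\sA$ of the variable $t$, which commutes with
$\dd/\dd t$. We denote by $\Res_P$ the coefficient of $\dd t/t$ in the expansion
of a form. The construction and Lemma~\ref{lem:res} give the following.

\begin{prop}\label{prop:res}
Let $u\in E'$.
\begin{itemize}
\item We have $\Res_P\dd u=0$.
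\item If $|u|=1$, the expansion of $u$ reduces to the Laurent expansion at $P$
  of the reduction $\bar u$, and $\Res_P(\dd u/u)=\ord_P\bar u$.
\item The expansion of a form which is regular on $\cC$ at $P$ has no negative
  powers of $t$.
\end{itemize}
\end{prop}

\subsection{Transcendence of the period}
Let $E_4(z)=1+240z+\cdots$ and $E_6(z)=1-504z-\cdots$ be the Eisenstein series,
seen as elements of $\ZZ[[z]]$.

\begin{Theo}[Bertrand \cite{Ber76}]\label{th:bertrand}
Let $z\in\QQ_p$ with $0<|z|<1$. Then at least one of the numbers $E_4(z)$ and
$E_6(z)$ is transcendental over $\QQ$.
\end{Theo}

The following consequence is well known.

\begin{Pro}\label{pr:transc}
If $a\in p\ZZ_p\setminus\{0\}$ is algebraic over $\QQ$, then
$\Omega=\sum_n\binom{2n}n^2a^n$ is transcendental.
\end{Pro}

\begin{proof}
Let $m(z)$ be the Legendre modulus as a series in the nome $z$. We have
$m(z)/16\in z+z^2\ZZ[[z]]$, so there is $z\in p\ZZ_p\setminus\{0\}$ with
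$m(z)=16a$. The classical expressions of $E_4(z^2)$ and $E_6(z^2)$ in terms of
$m$ and $\hg(\frac12,\frac12;1;m)$ (cf. \cite[Chapter~17]{Ber91}) are identities
in $\ZZ[[z]]$. We may thus evaluate them at this point, and we get
\begin{align*}
  E_4(z^2)&=\Omega^4\,(1-16a+256a^2),\\
  E_6(z^2)&=\Omega^6\,(1+16a)(1-8a)(1-32a).
\end{align*}
If $\Omega$ were algebraic, both numbers would be algebraic, in contradiction
with Theorem~\ref{th:bertrand}.
\end{proof}

\end{document}
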